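\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\vac}{|0\rangle}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\gr}{\mathrm{gr}\,}
\begin{document}

\title{Energy Bounds and Strong Locality of\\ Unitary Vertex Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely strongly generated unitary vertex superalgebra obeys energy bounds of optimal order and is strongly local. This establishes the conjecture of Carpi, Kawahigashi, Longo and Weiner for all such algebras. In particular, every unitary $W$-algebra and every unitary lisse vertex algebra generates a conformal net. We also show that a unitary quasi-lisse vertex algebra is lisse.
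\end{abstract}

\section{Introduction}

This paper concerns the passage from a unitary vertex algebra to a quantum field theory. Quantum reduction \cite{KRW}, \cite{KW} attaches a vertex algebra $W_k(\fg,f)$ to a Lie superalgebra $\fg$, an even nilpotent element $f$ and a level $k$. It produces the Virasoro algebra, the superconformal algebras and their higher spin analogues. When a quotient $V$ of $W_k(\fg,f)$ is unitary, one expects its fields, smeared with test functions on the circle, to generate a conformal net of von Neumann algebras.

The construction of this net, for any unitary $V$, was given in \cite{CKLW}, and in \cite{CGH} for superalgebras. It needs two analytic properties. First, $V$ must be \emph{energy-bounded}: the modes of each field must be bounded by a power of $L_0+1$. Second, $V$ must be \emph{strongly local}: the von Neumann algebras generated in disjoint intervals must (super)commute. It is conjectured in \cite{CKLW} that every simple unitary vertex operator algebra has both properties.

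We prove this conjecture, together with its super version, when $V$ is strongly generated by finitely many fields (Theorem~\ref{th:local}). The main step is Theorem~\ref{th:bounds}. It says that every field $\sum_m a_mz^{-m-\Delta}$ of conformal weight $\Delta>1$ satisfies, in every unitary module,
\begin{equation}\label{eq:main}
\|a_mv\|\le C(1+|m|)^{\Delta}\,\|(L_0+1)^{\Delta-1}v\| .
\end{equation}
The exponent $\Delta-1$ cannot be improved. No information on the operator product expansions is used. By the structure theorem \cite[Theorem 4.1]{KW}, all $W$-algebras are finitely strongly generated. Thus the following generate conformal nets (graded-local ones in the super case):
\begin{list}{}{}
\item all unitary quotients of the vertex algebras $W_k(\fg,f)$;
\item all unitary lisse ($=C_2$-cofinite) vertex algebras, in particular all unitary strongly rational ones;
\item all unitary subalgebras of these, such as their cosets and orbifolds.
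\end{list}

The same method has a purely algebraic consequence (Theorem~\ref{th:lisse}). If the conformal vector of a finitely strongly generated unitary $V$ is nilpotent in $V/C_2(V)$, then $V$ is lisse. In particular, a unitary quasi-lisse vertex algebra is lisse.

The idea behind (\ref{eq:main}) is as follows. Positivity bounds the square of a field of weight $\Delta$ by its commutator with itself, which has weight less than $2\Delta$. Strong generation expresses this commutator through the generators again. The loss of weight makes the resulting inequality close up.

Energy bounds and strong locality were previously obtained family by family. Linear bounds give both properties for algebras generated by currents and Virasoro fields \cite{GW}, \cite{BS}, \cite{CKLW}. Further rational examples, including lattice vertex algebras and the discrete series of $W$-algebras of type $ADE$, are treated in \cite{G}, \cite{T}. Energy bounds for certain extensions are proved in \cite{CT}. The closest work is that of Carpi, Tanimoto and Weiner \cite{CTW}. They identified $\Delta-1$ as the optimal order, showed that bounds of this order imply strong locality, and verified them for the $W_3$-algebra. Section~\ref{sec:5} is a version of their argument, included in order to cover superalgebras. The device of iterating a commutator along the energy levels, used in Lemma~\ref{lem:block}, comes from the Virasoro estimates of \cite{GW}, \cite{BS}. We are not aware of an earlier proof of even polynomial bounds in the present generality. The conjecture for vertex algebras that are not finitely strongly generated is not settled here.

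The ground field is $\CC$, and $\NN=\{1,2,\dots\}$. We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the vertex algebra, the module and the fields involved. Unless otherwise stated, $C$ does not depend on energy cutoffs, mode numbers or vectors of the module.

\section{Unitary vertex algebras and their modules}\label{sec:1}

By a \emph{vertex algebra} we mean a conformal vertex superalgebra $V=\oplus_{\Delta\in\frac12\ZZ,\,\Delta\ge0}V_\Delta$ such that $V_0=\CC\vac$, $\dim V_\Delta<\infty$, and $V_\Delta$ is even for $\Delta\in\ZZ$ and odd otherwise. We call $V$ \emph{even} if it has no odd part. The conformal vector is $\nu$, its modes are $L_m$, the central charge is $c_V$, and $\partial=L_{-1}$. Vectors of $V$ are taken homogeneous, and $\Delta_a$ is the weight of $a$. We write $Y(a,z)=\sum_m a_mz^{-m-\Delta_a}$, so that $(\partial a)_m=-(m+\Delta_a)a_m$ and
\begin{equation}\label{eq:comm}
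[a_m,b_n]=\sum_{j\ge0}\binom{m+\Delta_a-1}{j}(a_{(j)}b)_{m+n},\qquad \Delta_{a_{(j)}b}=\Delta_a+\Delta_b-j-1 .
\end{equation}

Let $V$ be unitary \cite{CKLW}, \cite{CGH}. A quasi-primary vector $a$ is \emph{Hermitian} if $a_m^*=a_{-m}$ for all $m$. For us the word Hermitian includes quasi-primary. We use the following standard facts. The vector $\nu$ is Hermitian. The spaces of quasi-primary and of primary vectors of a given weight are spanned by Hermitian vectors. The space $V$ is spanned by the vectors $\partial^ja$ with $a$ Hermitian, and it is generated as a Virasoro module by its primary vectors.

A \emph{unitary module} is a $V$-module $M$ with a positive definite Hermitian form, for which $a_m^*=a_{-m}$ for all Hermitian $a$. We also require that $L_0$ be diagonalizable and that, for every $N$, the sum $M_{\le N}$ of its eigenspaces with eigenvalues $\le N$ be finite-dimensional. Then $L_0\ge0$. We denote by $P_N$ the orthogonal projection onto $M_{\le N}$.

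Let $a$ be even and quasi-primary of weight $\Delta$. Antisymmetrizing (\ref{eq:comm}) removes the term $j=0$:
\begin{equation}\label{eq:aa}
[a_m,a_n]=\sum_{j=1}^{2\Delta-1}\bigl(u_j(m)-u_j(n)\bigr)(a_{(j)}a)_{m+n},\qquad u_j(x)=\tfrac12\tbinom{x+\Delta-1}{j}.
\end{equation}
Another special case of (\ref{eq:comm}) is
\begin{equation}\label{eq:La}
[L_p,a_n]=((\Delta-1)p-n)\,a_{p+n}+\sum_{j\ge3}\binom{p+1}{j}(L_{j-1}a)_{p+n}.
\end{equation}

A set $\G\subset V$ of vectors of positive weight \emph{strongly generates} $V$ if $V$ is spanned by $\vac$ and the vectors $(\partial^ja)_{(-1)}c$ with $a\in\G$, $j\ge0$, $c\in V$. Suppose that $V$ is unitary and has a finite such set. Replacing it by a basis of Hermitian vectors of all positive weights up to a bound, we may and shall assume that $\G$ consists of Hermitian vectors and contains $\nu$.

\section{Normally ordered products}\label{sec:2}

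Let $V$ be even and strongly generated by $\G$, and let $M$ be a unitary module. For $c\in V$ put
\[
c(\theta)=\sum_mc_me^{-im\theta}=c^{<}(\theta)+c_0+c^{>}(\theta),
\]
where $c^<$ and $c^>$ contain the modes with $m<0$ and $m>0$ respectively. These are sesquilinear forms on $M$. Changing $\theta$ amounts to conjugating by a rotation $e^{i\theta L_0}$, so the norms considered below do not depend on $\theta$.

A \emph{letter} is one of $b^<(\theta)$, $b_0$, $b^>(\theta)$, where $b=\partial^ja$ and $a\in\G$. Its type is $<$, $0$ or $>$, and its weight is $\Delta_b$. A \emph{word} is a product $X_1\cdots X_l$ of letters, $l\ge0$, in which the letters of type $>$ stand to the right of all the others. Its weight is the sum of the weights of its letters. Letters of type $>$ preserve $M_{\le N}$, and so do the adjoints of the other letters. Therefore
\begin{equation}\label{eq:word}
P_NX_1\cdots X_lP_N=(P_NX_1P_N)\cdots(P_NX_lP_N).
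\end{equation}

\begin{lemma}\label{lem:words}
For $c\in V$, the form $c(\theta)$ is a finite linear combination, with constant coefficients, of words of weight at most $\Delta_c$.
\end{lemma}

\begin{proof}
We use induction on $\Delta_c$, and may assume that $c=b_{(-1)}c'$ with $b=\partial^ja$, $a\in\G$. The formula for a normally ordered product gives
\[
c(\theta)=(b^<(\theta)+b_0)\,c'(\theta)+c'(\theta)\,b^>(\theta)-\sum_{-\Delta_b<m\le0}[b_me^{-im\theta},c'(\theta)].
\]
By (\ref{eq:comm}), the last sum is a linear combination of the forms $(b_{(i)}c')(\theta)$, $i\ge0$. Both $c'$ and the $b_{(i)}c'$ have weight less than $\Delta_c$.
\end{proof}

The next lemma reduces the super case to the even one. Let $F$ be the vertex algebra of one free fermion $\psi$. It is unitary.

\begin{lemma}\label{lem:fermion}
If $V$ is a finitely strongly generated vertex algebra, then so is the even part $U$ of $V\otimes F$.
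\end{lemma}

\begin{proof}
Let $C_1(U)$ be the span of all $\partial a$ and $a_{(-1)}b$ with $a,b\in U$ of positive weight. By \cite{KL}, it suffices to show that $C_1(U)$ has finite codimension.

Filter $V$ by the sum of the weights of the generators occurring in a normally ordered monomial. Then $\gr V$ is a commutative differential superalgebra, generated by the images of the generators \cite{Li}. It suffices to prove our claim for the even part of $\gr V\otimes F$. We write $\equiv$ for congruence modulo its subspace $C_1$.

Let $L^F_n$ be the Virasoro modes of $F$. The space $F$ is spanned by $\vac$, $\psi$, $\partial\psi$ and the subspaces $L^F_{-n}F$, $n\ge2$, because $\partial^2\psi\in\CC L_{-2}^F\psi$. Moreover $x\otimes L^F_{-n}u\equiv0$ for $n\ge2$, unless $x\otimes u$ has weight $0$ and $n=2$. So we need only consider $x\otimes u$, where $u\in\{\vac,\psi,\partial\psi\}$ and $x$ is a monomial in derivatives of the generators. Such a vector is $\equiv0$ if an even factor of $x$ can be split off, leaving a vector of positive weight. There remain
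\[
\partial^je\otimes\vac,\qquad \partial^jo\otimes\psi,\qquad \partial^jo\otimes\partial\psi,\qquad (\partial^no)(\partial^jo')\otimes\vac ,
\]
where $e$ is an even generator and $o,o'$ are odd generators.

The first vector is $\equiv0$ for $j\ge1$. Since derivatives are $\equiv0$, we have
\[
\partial^{j+1}o\otimes\partial\psi\equiv-\partial^jo\otimes\partial^2\psi\equiv0,\qquad \partial^{j+1}o\otimes\psi\equiv-\partial^jo\otimes\partial\psi .
\]
Finally, for $n\ge1$,
\[
0\equiv(o\otimes\psi)_{(-n)}(\partial^jo'\otimes\psi)=\pm\sum_{i=0}^n\tfrac1{i!}(\partial^io)(\partial^jo')\otimes\psi_{(i-n)}\psi\equiv\pm\tfrac1{n!}(\partial^no)(\partial^jo')\otimes\vac .
\]
The same holds with the roles of $n$ and $j$ exchanged. Only finitely many vectors are left.
\end{proof}

\section{A digression to smeared fields}\label{sec:3}

Let $M$ be a unitary module. Put $\|v\|_s=\|(L_0+1)^sv\|$, and let $M^\infty$ be the completion of $M$ with respect to all these norms. We call $M$ \emph{energy-bounded} if for each $a\in V$ there is an $s$ such that $\|a_mv\|\lesssim(1+|m|)^s\|v\|_s$. Assume this throughout the section.

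For even $a$ and $f=\sum f_me^{im\theta}\in C^\infty(S^1)$, the \emph{smeared field} $a(f)=\sum f_ma_m$ acts on $M^\infty$, and $a(f)v$ is continuous in $(f,v)$. It is symmetric if $a$ is Hermitian and $f$ is real. Odd fields are smeared in the same way with antiperiodic functions. Smeared fields with disjoint supports supercommute on $M^\infty$. We put $L(f)=\nu(f)$.

We recall two standard facts; see \cite{GW}, \cite{TL}, \cite{FH} and \cite[Sections 3 and 6]{CKLW}.

\medskip\noindent
(S1) Let $b$ be $\nu$ or a Hermitian vector of weight $1$, and let $f$ be real. Then $b(f)$ is essentially self-adjoint on $M^\infty$. The operators $e^{itb(f)}$ preserve $M^\infty$ and are bounded in each norm $\|\cdot\|_s$, locally uniformly in $t$. Their orbits in $M^\infty$ are smooth. Consequently $e^{itb(f)}$ commutes on $M^\infty$ with every smeared field that commutes with $b(f)$.

\medskip\noindent
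(S2) An orientation preserving diffeomorphism $\gamma$ of $S^1$ is implemented by a unitary operator $U_\gamma$, which is a product of operators $e^{iL(f)}$. If $a$ is even and primary of weight $\Delta$, then
\begin{equation}\label{eq:cov}
U_\gamma a(f)U_\gamma^*=a(\tilde f),\qquad \tilde f\circ\gamma=(\gamma')^{\Delta-1}f .
\end{equation}
For M\"obius transformations this holds for all even quasi-primary $a$. For $a=\nu$, the right side of (\ref{eq:cov}) acquires a scalar term, given by the Schwarzian derivative. We need it in one case. Let $g>0$, let $\alpha=2\pi/\int_0^{2\pi}g^{-1}d\theta$, and let $\gamma'=\alpha/g$. Then
\begin{equation}\label{eq:schw}
U_\gamma L(g)U_\gamma^*=\alpha L_0-\frac{c_V}{48\pi}\int_0^{2\pi}\Bigl(\frac{(g')^2}{g}+\alpha-g\Bigr)d\theta .
\end{equation}

The following lemma lets us pass from $a_1$ to $a_0$ without loss. Put
\[
\beta_m(a,s)=\sup_{N\in\NN}N^{-s}\|a_mP_N\|\in[0,\infty].
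\]
Since $a_m$ maps distinct eigenspaces of $L_0$ to orthogonal subspaces, we have $\|a_mv\|\le\beta_m(a,s)\|v\|_s$ for $s\ge0$.

\begin{lemma}\label{lem:mobius}
Let $a$ be even and quasi-primary of weight $\Delta\ge1$, and let $S>0$. There is a constant $C$ such that $\beta_0(a,s)\le C\beta_1(a,s)$ for all $s\in[0,S]$.
\end{lemma}

\begin{proof}
Let $U=e^{it(L_1+L_{-1})}$. By (S2), $Ua_1U^*=a(f)$ for a smooth $f$. Since $[L_{-1},a_1]=-\Delta a_0$, we have $f_0=-i\Delta t+O(t^2)$. Fix $t$ such that $f_0\ne0$. Averaging over rotations gives
\[
f_0\,a_0v=\frac1{2\pi}\int_0^{2\pi}e^{i\theta L_0}Ua_1U^*e^{-i\theta L_0}v\,d\theta .
\]
By (S1) and interpolation, $U^*$ is bounded in the norms $\|\cdot\|_s$ uniformly for $s\in[0,S]$. Hence $\|a_0v\|\le C'\beta_1(a,s)\|v\|_s$, with $C'$ independent of $s$. For $v\in M_{\le N}$ we have $\|v\|_s\le2^SN^s\|v\|$, and the lemma follows.
\end{proof}

\section{The energy bounds}\label{sec:4}

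\begin{theorem}\label{th:bounds}
Let $V$ be a finitely strongly generated unitary vertex algebra, let $M$ be a unitary $V$-module, and let $a\in V_\Delta$. Then, for all $m$ and all $v\in M$:
\begin{enumerate}
\item[(a)] $\|a_mv\|\lesssim(1+|m|)^\Delta\|v\|_{\Delta-1}$ if $\Delta>1$;
\item[(b)] $\|a_mv\|\lesssim(1+|m|)^{1/2}\|v\|_{1/2}$ if $\Delta\le1$.
\end{enumerate}
\end{theorem}

Part (b) is well known. We deduce the theorem from four lemmas, in which $V$ is assumed to be even. For $c\in V$, $N\in\NN$ and $K\in\NN\cup\{\infty\}$, put
\[
\|c\|_{N,K}=\Bigl\|P_N\sum_{|m|<K}c_m\,P_N\Bigr\|,\qquad \|c\|_N=\|c\|_{N,\infty}.
\]
Thus $\|c\|_{N,1}=\|c_0P_N\|$. Averaging over rotations shows that $\|c_mP_N\|\le\|c\|_{N+|m|}$.

We shall repeatedly use the following remark. One has $(\partial^ja)_m=p(m)a_m$, where $p$ is a polynomial of degree $j$, and $[L_0,a_m]=-ma_m$. Hence
\begin{equation}\label{eq:der}
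\Bigl\|P_N\sum_{m\in I}(\partial^ja)_mP_N\Bigr\|\lesssim N^j\Bigl\|P_N\sum_{m\in I}a_mP_N\Bigr\|,
\end{equation}
uniformly in $I\subset\ZZ$.

For Hermitian $a$ and a finite set $I\subset\NN$, let
\[
q(a,I,N)=\Bigl\|\sum_{m\in I}a_{-m}a_mP_N\Bigr\|.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\Bigl\|\sum_{m\in I}a_mP_N\Bigr\|^2\le|I|\;q(a,I,N).
\end{equation}
Let $I_K=\{K,K+1,\dots,2K-1\}$.

\begin{lemma}\label{lem:block}
Let $a$ be Hermitian of weight $\Delta\ge1$. Let $I\subset I_K$, and let $K'\in\NN\cup\{\infty\}$ exceed all differences of elements of $I$. Then
\[
q(a,I,N)\lesssim\frac NK\sum_{j=1}^{2\Delta-1}K^j\,\|a_{(j)}a\|_{N,K'} .
\]
\end{lemma}

\begin{proof}
Write $q(n)=q(a,I,n)$ for $n\le N$. Since $L_0\ge0$, we have $q(n)=0$ for $n<K$. Consider the map
\[
A:M_{\le n}\to\bigoplus_{m\in I}M_{\le n-K},\qquad v\mapsto(a_mv)_{m\in I}.
\]
Then $q(n)=\|A\|^2=\|A^*\|^2$. For $\xi=(\xi_m)$ in the target space,
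\begin{align*}
\|A^*\xi\|^2&\le\Bigl\|\sum_ma_{-m}\xi_m\Bigr\|^2\\
&=\sum_{m,m'}\langle a_{m'}\xi_m,a_m\xi_{m'}\rangle+\sum_{m,m'}\langle\xi_m,[a_m,a_{-m'}]\xi_{m'}\rangle .
\end{align*}
The modulus of the first sum is at most $\sum_{m,m'}\|a_{m'}\xi_m\|^2\le q(n-K)\|\xi\|^2$.

To estimate the second sum, put $\xi(\theta)=\sum\xi_me^{-im\theta}$. For any $c\in V$ and any two vectors $\eta,\xi$ of the target space,
\[
\sum_{m,m'}\langle\eta_m,c_{m-m'}\xi_{m'}\rangle=\frac1{2\pi}\int_0^{2\pi}\Bigl\langle\eta(\theta),\sum_{|l|<K'}c_le^{-il\theta}\,\xi(\theta)\Bigr\rangle d\theta .
\]
The modulus of this is at most $\|c\|_{N,K'}\|\eta\|\|\xi\|$. We apply this to the terms of (\ref{eq:aa}), absorbing $u_j(m)$ into $\eta$, or $u_j(-m')$ into $\xi$. Since $|u_j(\pm m)|\lesssim K^j$ for $m\in I$, we obtain
\[
q(n)\le q(n-K)+C\sum_{j\ge1}K^j\|a_{(j)}a\|_{N,K'} .
\]
It remains to iterate this inequality at most $N/K$ times.
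\end{proof}

\begin{lemma}\label{lem:point}
For every $c\in V$ one has $\|c\|_N\lesssim N^{\Delta_c}$. In particular, $M$ is energy-bounded.
\end{lemma}

\begin{proof}
Let $\rho=\rho(N)$ be the largest of the numbers
\[
N,\qquad \|a_0P_N\|^{1/\Delta_a},\qquad \|a^>(0)P_N\|^{1/\Delta_a}\qquad(a\in\G).
\]
It is finite, since $\G$ is finite and $\dim M_{\le N}<\infty$. Note that $a^<$ is adjoint to $a^>$. So, by (\ref{eq:der}), a letter $X$ of weight $w$ satisfies $\|P_NXP_N\|\lesssim\rho^w$. Lemma~\ref{lem:words} and (\ref{eq:word}) now give
\begin{equation}\label{eq:rho}
\|c\|_N\lesssim\rho^{\Delta_c}\qquad(c\in V).
\end{equation}
We must show that $\rho\lesssim N$. Fix $a\in\G$, of weight $\Delta$.

For $K\le N\le\rho$, Lemma~\ref{lem:block} with $K'=\infty$ and (\ref{eq:rho}) give
\begin{equation}\label{eq:q}
q(a,I_K,N)\lesssim\frac NK\sum_{j\ge1}K^j\rho^{2\Delta-1-j}\lesssim N\rho^{2\Delta-2}.
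\end{equation}
We apply (\ref{eq:cs}) and sum over the powers of two $K\le N$. The sum is geometric, and we get
\[
\|a^>(0)P_N\|\lesssim N\rho^{\Delta-1}.
\]

To bound $a_0$, put $p=N+1$. Then $L_p$ and $a_p$ annihilate $M_{\le N}$. For unit vectors $u,v\in M_{\le N}$ we therefore have $\|L_{-p}u\|^2=\langle u,[L_p,L_{-p}]u\rangle\lesssim N^3$. By (\ref{eq:aa}) and (\ref{eq:rho}) we also have
\[
\|a_{-p}v\|^2=\langle v,[a_p,a_{-p}]v\rangle\lesssim\sum_{j\ge1}N^j\rho^{2\Delta-1-j}\lesssim N\rho^{2\Delta-2}.
\]
Now (\ref{eq:La}) with $n=-p$ gives
\[
p\Delta\,|\langle u,a_0v\rangle|\le|\langle L_{-p}u,a_{-p}v\rangle|+C\sum_{j=3}^{\Delta+1}N^j\rho^{\Delta+1-j}\lesssim N^2\rho^{\Delta-1}.
\]
Hence $\|a_0P_N\|\lesssim N\rho^{\Delta-1}$.

We conclude that either $\rho=N$, or $\rho^{\Delta_a}\le CN\rho^{\Delta_a-1}$ for some $a\in\G$. In both cases $\rho\lesssim N$.
\end{proof}

\begin{lemma}\label{lem:L2}
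Let $a$ be Hermitian of weight $\Delta\ge1$. Then:
\begin{enumerate}
\item[(a)] $\|a_0P_N\|\lesssim N^{\Delta-1/2}$;
\item[(b)] $\sum_{m>0}\|a_mv\|^2\lesssim N^{2\Delta-1}\|v\|^2$ for $v\in M_{\le N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:point}, the computation (\ref{eq:q}) applies to any Hermitian $a$, with $N$ in place of $\rho$. Thus $q(a,I_K,N)\lesssim N^{2\Delta-1}$. For $K=1$ this says that $\beta_1(a,\Delta-\frac12)<\infty$, and (a) follows from Lemma~\ref{lem:mobius}.

Let $K\le N$ be a power of two. Using (a), and summing (\ref{eq:cs}) over the smaller powers of two, we find $\|a\|_{N,K}\lesssim(K/N)^{1/2}N^\Delta$. By (\ref{eq:der}) this extends to derivatives of Hermitian vectors. So
\begin{equation}\label{eq:res}
\|c\|_{N,K}\lesssim(K/N)^{1/2}N^{\Delta_c}\qquad\text{for all $c\in V$ with $\Delta_c\ge1$.}
\end{equation}
For $\Delta_c=0$ we have simply $\|c\|_{N,K}\lesssim1$.

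Suppose that $\Delta\ge2$, and apply Lemma~\ref{lem:block} again, now with $K'=K$. The vector $a_{(1)}a$ has weight $2\Delta-2\ge2$. So by (\ref{eq:res}) the term $j=1$ is $\lesssim(K/N)^{1/2}N^{2\Delta-1}$. Each term with $j\ge2$ is $\lesssim(K/N)^{j-1}N^{2\Delta-1}$. Thus
\[
q(a,I_K,N)\lesssim(K/N)^{1/2}N^{2\Delta-1}.
\]
Summing over the powers of two $K\le N$ proves (b).

Suppose that $\Delta=1$. By (\ref{eq:aa}), $[a_m,a_n]=\|a\|^2m\,\delta_{m,-n}$. So $M$ is spanned by vectors $a_{-m_1}\cdots a_{-m_l}u$, where all $m_i>0$ and $u$ is an eigenvector of $L_0$ killed by the $a_m$ with $m>0$. On such a vector $\sum_{m>0}a_{-m}a_m$ acts as $\|a\|^2\sum m_i$. Hence $\sum_{m>0}a_{-m}a_m\le\|a\|^2L_0$.
\end{proof}

\begin{lemma}\label{lem:zero}
If $\Delta_c\ge2$, then $\|c_0P_N\|\lesssim N^{\Delta_c-1}$.
\end{lemma}

\begin{proof}
The operator $c_0$ is the mean value of $c(\theta)$. By Lemma~\ref{lem:words}, we have to estimate the mean value of $\langle u,X_1\cdots X_lv\rangle$, for a word of weight $w\le\Delta_c$ and unit vectors $u,v\in M_{\le N}$.

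Let $b=\partial^ja$ with $a\in\G$. By the proof of Lemma~\ref{lem:point}, the letters attached to $b$ have norm $\lesssim N^{\Delta_b}$ on $M_{\le N}$. By Lemma~\ref{lem:L2} and Parseval's identity,
\begin{gather*}
\|b_0P_N\|\lesssim N^{\Delta_b-1/2},\\
\int_0^{2\pi}\bigl(\|b^>(\theta)v\|^2+\|b^<(\theta)^*v\|^2\bigr)d\theta\lesssim N^{2\Delta_b-1}\|v\|^2\qquad(v\in M_{\le N}).
\end{gather*}
There are three cases.

(i) The word contains letters of both types $<$ and $>$. Then it has the form $Z\,b^<(\theta)\,Y(\theta)\,\tilde b^>(\theta)$, where $Z$ is a product of zero modes and $Y$ is a word. We apply the Cauchy--Schwarz inequality in $\theta$ to the vectors $b^<(\theta)^*Z^*u$ and $\tilde b^>(\theta)v$. Each of the two displayed letters gains a factor $N^{-1/2}$, so the mean value is $\lesssim N^{w-1}$.

(ii) The word contains letters of exactly one of the types $<$, $>$. Then its mean value is $0$.

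(iii) The word is a product of $l$ zero modes. If $l\ge2$, it is $\lesssim N^{w-1}$. If $l=0$, it is the identity. If $l=1$, it is a multiple of $a_0$ for some $a\in\G$ with $\Delta_a\le w$. When $\Delta_a=1$, this is $\lesssim N^{1/2}$.

For $0\le\epsilon\le\frac12$ put
\[
x(\epsilon)=\max\{\beta_0(a,\Delta_a-1+\epsilon)\mid a\in\G,\ \Delta_a\ge2\}.
\]
By Lemma~\ref{lem:L2}(a), $x(\frac12)<\infty$. The three cases show that
\begin{equation}\label{eq:eps}
\|c_0P_N\|\lesssim(1+x(\epsilon))\,N^{\Delta_c-1+\epsilon}\qquad(\Delta_c\ge2),
\end{equation}
with a constant independent of $\epsilon$. For $\Delta_c\le1$ we have $\|c_0P_N\|\lesssim N^{1/2}$.

Now let $a\in\G$ have weight $\Delta\ge2$. The vectors $a_{(j)}a$ with $j\ge1$ have weight at most $2\Delta-2$. So Lemma~\ref{lem:block}, with $K=K'=1$, gives
\[
\|a_1P_N\|^2\lesssim N\sum_{j\ge1}\|(a_{(j)}a)_0P_N\|\lesssim(1+x(\epsilon))\,N^{2\Delta-2+\epsilon}.
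\]
By Lemma~\ref{lem:mobius}, it follows that
\[
x(\epsilon/2)^2\le C(1+x(\epsilon)),
\]
where $C$ does not depend on $\epsilon$. By induction, $x(2^{-n})\le\max(x(\frac12),C+1)$ for all $n\in\NN$. Letting $n\to\infty$ in (\ref{eq:eps}), with $N$ fixed, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounds}]
First let $V$ be even, and let $a$ be Hermitian of weight $\Delta\ge2$. Let $m\ge1$. Lemma~\ref{lem:block} with $I=\{m\}$, $K=m$, $K'=1$, together with Lemma~\ref{lem:zero}, gives $\|a_mP_N\|^2\lesssim m^{2\Delta-2}N^{2\Delta-2}$. Next,
\[
\|a_{-m}v\|^2=\|a_mv\|^2+\langle v,[a_m,a_{-m}]v\rangle ,
\]
so that $\|a_{-m}P_N\|^2\lesssim m^{2\Delta-1}N^{2\Delta-2}$ by (\ref{eq:aa}). The case $m=0$ is Lemma~\ref{lem:zero}. This proves (a) for Hermitian $a$. Part (b) follows in the same way from Lemma~\ref{lem:L2}. Applying $\partial$ multiplies $a_m$ by a linear function of $m$ and raises the weight by $1$. Hence the theorem holds for all $a$.

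Now let $V$ be arbitrary. By Lemma~\ref{lem:fermion}, the case just proved applies to the even part of $V\otimes F$ and its unitary module $M\otimes F$. Restricting to $M\otimes\vac$, we obtain the theorem for all even $a\in V$. If $a$ is odd and Hermitian, then
\[
\|a_mv\|^2+\|a_{-m}v\|^2=\sum_{j\ge0}\binom{m+\Delta-1}{j}\langle v,(a_{(j)}a)_0v\rangle .
\]
The vectors $a_{(j)}a$ are even, of weight at most $2\Delta-1$. So for $\Delta\ge\frac32$ and $v\in M_{\le N}$ the right side is $\lesssim(1+|m|)^{2\Delta-1}N^{2\Delta-2}\|v\|^2$. For $\Delta=\frac12$ it is a constant multiple of $\|v\|^2$. Derivatives are treated as before.
\end{proof}

\section{Strong locality}\label{sec:5}

Let $V$ be unitary and energy-bounded. For an open non-dense interval $I\subset S^1$, let $\A_V(I)$ be the von Neumann algebra generated by the closures of all smeared fields $a(f)$ with $f$ supported in $I$. One calls $V$ \emph{strongly local} if $\A_V(I)$ and $\A_V(J)$ supercommute whenever $I\cap J=\emptyset$. The following facts are proved in \cite[Sections 6--8]{CKLW} for even $V$, and in \cite{CGH} in general.

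\medskip\noindent
(S3) If $V$ is strongly local, then $\A_V$ is an irreducible (graded-local) conformal net.

\medskip\noindent
(S4) A unitary subalgebra of a strongly local vertex algebra is strongly local.

\medskip\noindent
(S5) Suppose that $V$ is generated by a set of Hermitian vectors, and that the von Neumann algebras generated by their smeared fields in disjoint intervals supercommute. Then $V$ is strongly local.

\begin{theorem}\label{th:local}
Every finitely strongly generated unitary vertex algebra $V$ is energy-bounded and strongly local. Hence it generates an irreducible conformal net, which is graded-local if $V$ is not even.
\end{theorem}

In the next three lemmas $V$ is as in the theorem and $M=V$. Let $\mathcal F$ consist of $\nu$ and all even Hermitian primary vectors of positive weight. We call the following operators on $V^\infty$ \emph{admissible}:
\begin{list}{}{}
\item $b(f)$, where $b\in\mathcal F$ has weight $1$ and $f$ is real;
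\item $a(g^{\Delta-1})$, where $a\in\mathcal F$ has weight $\Delta\ge2$, and $g=h^2$ with $h$ smooth and real.
\end{list}

\begin{lemma}[cf.\ \cite{CTW}]\label{lem:localbound}
Let $A=a(g^{\Delta-1})$ be admissible, $\Delta\ge2$. Then $A$ commutes with $L(g)$ on $V^\infty$, and there is a real number $r$ such that
\[
\|Av\|\lesssim\|(L(g)+r)^{\Delta-1}v\|\qquad(v\in V^\infty).
\]
\end{lemma}

\begin{proof}
This is trivial for $a=\nu$, so let $a$ be primary. By (\ref{eq:La}), $[L(g),a(f)]=-i\,a((\Delta-1)g'f-gf')$. This vanishes for $f=g^{\Delta-1}$.

Let $0<\delta\le1$, and let $\alpha$ and $\gamma$ be attached to $g_\delta=g+\delta$ as in (S2). Then
\[
U_\gamma a(g_\delta^{\Delta-1})U_\gamma^*=\alpha^{\Delta-1}a_0,\qquad U_\gamma(L(g_\delta)+r_\delta)U_\gamma^*=\alpha(L_0+1),
\]
where $r_\delta$ is determined by (\ref{eq:schw}). The numbers $r_\delta$ are bounded, because $\alpha\le\max g_\delta$ and $(g_\delta')^2/g_\delta\le4(h')^2$. By Theorem~\ref{th:bounds},
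\begin{align*}
\|a(g_\delta^{\Delta-1})v\|&=\alpha^{\Delta-1}\|a_0U_\gamma v\|\\
&\le C\|(\alpha(L_0+1))^{\Delta-1}U_\gamma v\|=C\|(L(g_\delta)+r_\delta)^{\Delta-1}v\|,
\end{align*}
with $C$ independent of $\delta$. Now let $\delta\to0$ along a sequence for which $r_\delta$ converges.
\end{proof}

\begin{remark}
Suppose that $a$ is primary and $\|a_0v\|\lesssim\|v\|_s$ with $0\le s<\Delta-1$. The same computation then has an extra factor $\alpha^{\Delta-1-s}$. If $h$ vanishes on an interval, then $\alpha\to0$, and so $a(g^{\Delta-1})=0$. Since $h$ is otherwise arbitrary, $a=0$. Thus the exponent in (\ref{eq:main}) is optimal, as was observed in \cite{CTW}.
\end{remark}

\begin{lemma}\label{lem:sa}
Admissible operators are essentially self-adjoint. If two of them have disjoint supports, then the unitary groups generated by their closures commute.
\end{lemma}

\begin{proof}
For operators of weight $1$, and for pairs involving such an operator, the statements follow from (S1).

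Let $A=a(g^{\Delta-1})$ with $\Delta\ge2$, and let $S$ be the closure of $L(g)$. Choose a real function $\chi$ with $\chi(0)=1$ whose Fourier transform is smooth and compactly supported. Put $E_n=\chi(S/n)$. Then $E_n\to1$ strongly. By (S1), $E_n$ preserves $V^\infty$ and commutes there with every smeared field that commutes with $L(g)$. In particular it commutes with $A$. By Lemma~\ref{lem:localbound}, $AE_n$ extends to a bounded self-adjoint operator $A_n$.

Suppose that $A^*\xi=\pm i\xi$. The identity $\langle\xi,A_nv\rangle=\langle A^*\xi,E_nv\rangle$ holds for $v\in V^\infty$, hence by continuity for $v=\xi$. For $v=\xi$ its left side is real and its right side is imaginary. So $\langle\xi,E_n\xi\rangle=0$ for all $n$, and $\xi=0$. Thus $A$ is essentially self-adjoint. For $v\in V^\infty$ we have $A_nv=E_nAv\to Av$. Therefore $e^{itA_n}\to e^{it\bar A}$ strongly.

Let $A'$ be a second such operator, with support disjoint from that of $A$. Define $E'_n$ and $A'_n$ in the same way. By locality and (S1), the operators $A$, $E_n$, $A'$, $E'_n$ commute pairwise on $V^\infty$. So the bounded operators $A_n$ and $A'_n$ commute. Letting $n\to\infty$, we see that $e^{it\bar A}$ and $e^{it'\bar A'}$ commute.
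\end{proof}

Let $\B(I)$ be the von Neumann algebra generated by the closures of the admissible operators supported in $I$.

\begin{lemma}\label{lem:aff}
If $a\in\mathcal F$ and $f$ is supported in $I$, then the closure of $a(f)$ is affiliated with $\B(I)$.
\end{lemma}

\begin{proof}
Choose an open interval $I_0$ containing the support of $f$, with closure in $I$. We claim that $a(f)$ is a linear combination of admissible operators supported in $I_0$. We may assume that $f$ is real and $\Delta_a\ge2$. Put $l=2\Delta_a-2$. Take a real smooth $\phi$, supported in $I_0$ and equal to $1$ on the support of $f$, and a constant $R>\max|f|$. Then
\[
f=\bigl(\phi\,(R+f)^{1/l}\bigr)^l-R\,\phi^l ,
\]
which proves the claim.

Let $x$ commute with $\B(I)$. Put $x_\mu=\int\mu(t)e^{itL_0}xe^{-itL_0}dt$, where $\mu$ is smooth and supported close to $0$. Then $x_\mu$ commutes with $\B(I_0)$ and preserves $V^\infty$. By the claim, $x_\mu$ commutes with $a(f)$ on $V^\infty$, hence with its closure. As $\mu$ tends to the delta function, $x_\mu\to x$ strongly. So $x$ commutes with the closure of $a(f)$.
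\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
Energy-boundedness is contained in Theorem~\ref{th:bounds}. By Lemmas~\ref{lem:sa} and~\ref{lem:aff}, the von Neumann algebras generated in disjoint intervals by the smeared fields of $\mathcal F$ commute. The set $\mathcal F$ generates the even part of $V$. So, if $V$ is even, the theorem follows from (S5) and (S3).

In general, we apply the three lemmas to $V\otimes F$. This vertex algebra is generated by its even part and $\psi$. Indeed, an odd vector $u$ equals $\psi_{(0)}\psi_{(-1)}u+\psi_{(-1)}\psi_{(0)}u$. The operators $\psi(f)$ are bounded and preserve the space of smooth vectors. On that space they supercommute with all smeared fields of disjoint support, hence they supercommute with the closures of these fields. By (S5), $V\otimes F$ is strongly local. By (S4), so is $V$.
\end{proof}

\section{Unitarity and the lisse property}\label{sec:6}

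Let $C_2(V)$ be the span of the vectors $a_{(-2)}b$, and let $R_V=V/C_2(V)$ be Zhu's Poisson algebra. One calls $V$ \emph{lisse} if $\dim R_V<\infty$. A finitely strongly generated $V$ is \emph{quasi-lisse} if the reduced spectrum of $R_V$, called the associated variety, has finitely many symplectic leaves.

\begin{theorem}\label{th:lisse}
Let $V$ be a finitely strongly generated unitary vertex algebra.
\begin{enumerate}
\item[(a)] If the image of $\nu$ in $R_V$ is nilpotent, then $V$ is lisse.
\item[(b)] If $V$ is quasi-lisse, then $V$ is lisse.
\end{enumerate}
\end{theorem}

The proof rests on a sharper bound, valid on vectors killed by all high modes. For $k\in\NN$ let
\[
\K_k=\{\xi\in V\mid c_m\xi=0\text{ for all $c\in V$ and all $m>k\Delta_c$}\}.
\]
By (\ref{eq:comm}), each mode $a_m$ maps $\K_k$ into some $\K_{k'}$. In this section, constants may depend on $k$ and on the mode numbers.

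Let $\xi\in\K_k$. In the expansion of $(b_{(-1)}c')_m\xi$ as a normally ordered product, only finitely many terms are non-zero, and their range does not depend on $\xi$. By induction on the weight we obtain the following statement.

\medskip\noindent
$(*)$ On $\K_k$, each mode $c_m$ equals a finite linear combination of products of modes of generators, whose weights add up to at most $\Delta_c$.

\begin{lemma}\label{lem:half}
Let $\kappa>\frac12$. For all $c\in V$, $m$ and $k$,
\begin{equation}\label{eq:kappa}
\|c_m\xi\|\lesssim N^{\kappa\Delta_c}\|\xi\|\qquad(\xi\in\K_k\cap V_{\le N}).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{th:bounds}, (\ref{eq:kappa}) holds for $\kappa=1$. Assume that it holds for some $\kappa\in(\frac12,1]$. Let $a\in\G$ have weight $\Delta$, let $\xi\in\K_k\cap V_{\le N}$, and put $\eta=a_m\xi$. We claim that
\begin{equation}\label{eq:gain}
\|\eta\|\lesssim N^{1/2+\kappa(\Delta-1)}\|\xi\| .
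\end{equation}
If $a$ is odd, then $\|\eta\|^2\le\langle\xi,(a_{-m}a_m+a_ma_{-m})\xi\rangle\lesssim N^{\kappa(2\Delta-1)}\|\xi\|^2$. This implies (\ref{eq:gain}), since $\kappa\le1$.

Let $a$ be even. Choose $n$ large, depending only on $a$, $k$ and $m$, and put $p=n+m$. We can arrange that $L_p\xi=L_p\eta=a_n\xi=0$ and that $\lambda=(\Delta-1)p+n>0$. Then $\|L_{-p}\eta\|^2\lesssim N\|\eta\|^2$. By (\ref{eq:aa}), also $\|a_{-n}\xi\|^2\lesssim N^{\kappa(2\Delta-2)}\|\xi\|^2$. By (\ref{eq:La}),
\[
\lambda\|\eta\|^2\le|\langle L_{-p}\eta,a_{-n}\xi\rangle|+CN^{\kappa(\Delta-1)}\|\eta\|\|\xi\| ,
\]
and (\ref{eq:gain}) follows.

Let $D$ be the largest weight in $\G$. By (\ref{eq:gain}), the generators satisfy (\ref{eq:kappa}) with $\kappa$ replaced by $\kappa-(\kappa-\frac12)/D$. By $(*)$, so do all $c\in V$. Iterating, we get exponents that tend to $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lisse}]
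Part (b) follows from (a), because $\nu$ is nilpotent in $R_V$ when $V$ is quasi-lisse \cite{AK}.

To prove (a), choose a power of two $l$ such that $c=L_{-2}^l\vac$ lies in $C_2(V)$. Suppose that $V$ is not lisse. Then for arbitrarily large $N$ there is a unit vector $v\in V_N$ orthogonal to $C_2(V)$. If $a$ is Hermitian and $m>\Delta_a$, then $a_{-m}V\subset C_2(V)$, so that $a_mv=0$. Hence $v\in\K_1$.

The vector $c$ is a sum of vectors $a_{(-2)}b$ with $\Delta_a+\Delta_b=2l-1$. On $\K_1$, the zero mode of $a_{(-2)}b$ is a finite linear combination of products of a mode of $a$ and a mode of $b$. So Lemma~\ref{lem:half} gives
\begin{equation}\label{eq:upper}
|\langle v,c_0v\rangle|\lesssim N^{\kappa(2l-1)}\qquad\text{for every }\kappa>\tfrac12 .
\end{equation}

On the other hand, $c_0$ is the sum of the products $L_{m_1}\cdots L_{m_l}$, each taken in normal order, over all $l$-tuples with $\sum m_i=0$. On $\K_1$ only a fixed finite set of tuples contributes. Each $L_m$ is $O(N)$ on $V_{\le N}$, so reordering the factors changes the expectation value in $v$ by $O(N^{l-1})$. A factor with $m_i>2$ can be moved to the right, and a factor with $m_i<-2$ to the left; in both cases we get $0$. Putting $t=\sum_{|m|\le2}L_m$, we conclude that
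\[
\langle v,c_0v\rangle=\langle v,t^lv\rangle+O(N^{l-1}).
\]
The operator $t$ is symmetric and $\langle v,tv\rangle=N$. Repeated use of the Cauchy--Schwarz inequality gives $\langle v,t^lv\rangle\ge N^l$. For $\kappa$ close to $\frac12$ and $N$ large, this contradicts (\ref{eq:upper}).
\end{proof}

\section{Examples}\label{sec:7}

\subsection{$W$-algebras.}
Let $\fg$ be a simple finite-dimensional Lie superalgebra with a non-degenerate even invariant form. Let $f$ belong to an $s\ell_2$-triple in its even part, and let $k\neq-h^\vee$. By \cite[Theorem 4.1]{KW}, the conformal vertex algebra $W_k(\fg,f)$ is strongly generated by $\dim\fg^f$ fields of weight at least $1$. So Theorems~\ref{th:bounds} and~\ref{th:local} apply to its simple quotient whenever that quotient is unitary. In particular, the fields satisfy (\ref{eq:main}) in all unitary modules, and they generate a conformal net.

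For principal $f$ this covers the $W_n$-algebras for all $n$ and all unitary values of the central charge, as well as the principal $W$-algebras of the other types. The case $n=3$ is the result of \cite{CTW}. For minimal $f$ it covers the unitary superconformal algebras classified in \cite{KMP1}. For the unitarity of $W$-algebras in general, see \cite{KMP2}.

\subsection{Lisse vertex algebras.}
A lisse vertex algebra is finitely strongly generated \cite{GN}. Hence every unitary lisse vertex algebra is strongly local. This includes all unitary strongly rational vertex operator algebras, and in particular the holomorphic ones of any central charge. By (S4), their unitary subalgebras are strongly local as well, whether or not they are finitely strongly generated.

\subsection{Admissible levels.}
Let $\fg$ be a simple Lie algebra and let $k$ be admissible. By \cite{A}, the associated variety of the simple affine vertex algebra $V$ of level $k$ is the closure of a nilpotent orbit $\mathbb O_k$. For $f$ in this closure, the reduction $H_f(V)$ is a non-zero quotient of $W_k(\fg,f)$. Its associated variety is the intersection of $\overline{\mathbb O}_k$ with the Slodowy slice at $f$. So $H_f(V)$ is quasi-lisse, and it is lisse only if $f\in\mathbb O_k$. By Theorem~\ref{th:lisse}, $H_f(V)$ can be unitary only if $f\in\mathbb O_k$.

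\end{document}
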